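\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{Absence of projections in $q$-Gaussian C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{que*}{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\H{{\mathcal{H}}}
\def\F{{\mathcal{F}}}
\def\G{{\mathcal{G}}}
\def\A{{\mathcal{A}}}
\def\B{{\mathcal{B}}}
\def\C{{\mathbb{C}}}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\BB{{\mathbb{B}}}
\def\KK{{\mathbb{K}}}

\begin{document}

\maketitle

\begin{abstract}
For every $-1<q<1$ and every separable real Hilbert space $\H_\R$, we show that the $q$-Gaussian C$^*$-algebra $\A_q(\H_\R)$ is $KK$-equivalent to $\C$, and therefore has no projections other than $0$ and $1$. The same holds for mixed $q$-Gaussian algebras and for finitely generated tracial Yang--Baxter deformations.
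\end{abstract}

\section*{Introduction}

Bo\.zejko and Speicher \cite{BS91,BS94} realized the relations
\[
\ell(\xi)^*\ell(\eta)-q\,\ell(\eta)\ell(\xi)^*=\langle\xi,\eta\rangle 1,\qquad -1<q<1,
\]
on a deformed Fock space. The operators $s(\xi)=\ell(\xi)+\ell(\xi)^*$, with $\xi$ in a real Hilbert space $\H_\R$, generate the $q$-Gaussian C$^*$-algebra $\A_q(\H_\R)$, which carries a faithful trace. Suppose that $\dim\H_\R\geq2$. Then the weak closure of this algebra is a factor \cite{Ri05}. The algebra itself is exact \cite{KN11}, and it has recently been shown to be simple with a unique trace \cite{AJW26} and to have stable rank one and strict comparison \cite{KP26}.

This list leaves out the $K$-theory, and with it the question of Kadison--Kaplansky type: does $\A_q(\H_\R)$ contain a non-trivial projection? Equivalently, can the spectrum of a self-adjoint polynomial in $q$-Gaussian variables have a gap? For $q=0$ the algebra embeds in the reduced C$^*$-algebra of a free group, so the answer is no by the theorem of Pimsner and Voiculescu \cite{PV82}, and the $K$-groups are given by Germain's work on free products \cite{Ge96}. Free transport \cite{GS14} gives an isomorphism $\A_q(\R^d)\cong\A_0(\R^d)$ when $|q|$ is below a threshold that depends on $d$; see \cite{Ne15,NZ16} for non-tracial and mixed versions. We know of no answer outside such perturbative ranges. In infinite dimension a reduction to the free case is impossible, since $\A_q(\ell^2)\not\cong\A_0(\ell^2)$ for every $q\neq0$ \cite{BCKW23}. Kuzmin \cite{Ku23} identified the larger algebra generated by the operators $\ell(\xi)$ with the Cuntz--Toeplitz algebra for all $q$, but that algebra has many projections.

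Our starting point is Wen's proof that the generator subalgebra is singular \cite{Wen16}. It rests on the observation that an operator which has to travel across a word of length $n$ picks up a factor $q^n$, so that the deviation from the free case is square-summable. We apply this to the whole algebra in place of one generator. There are then $d^n$ words of length $n$, and square-summability is lost as soon as $dq^2\geq1$. However, the operator which moves a letter across a word is still \emph{compact}, and this is what Kasparov theory requires. We use it to join the coarse bimodule, through its own compact perturbations, to a bimodule which has the trivial one as a direct summand. This leads to the following result.

\begin{thm*}
Let $-1<q<1$ and let $\H_\R$ be a separable real Hilbert space. The unital inclusion $\C\subset\A_q(\H_\R)$ is a $KK$-equivalence. In particular
\[
K_0(\A_q(\H_\R))=\Z[1],\qquad K_1(\A_q(\H_\R))=0,
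\]
and the only projections in $\A_q(\H_\R)$ are $0$ and $1$.
\end{thm*}

The proof only uses the braid relation, and we give it for an arbitrary Yang--Baxter operator of norm less than one on a finite dimensional space (Theorem \ref{main}). As a result the theorem also holds for mixed $q$-Gaussian algebras with $\sup|q_{ij}|<1$, and all $q$-Araki--Woods C$^*$-algebras have the same $K$-groups. Compactness fails at norm one, and we do not know the answer to the following.

\begin{que*}
Is a mixed $q$-Gaussian C$^*$-algebra still projectionless if the values $q_{ij}=\pm1$ are allowed for $i\neq j$?
\end{que*}

Several ingredients besides the idea from \cite{Wen16} come from earlier work. The shape of the homotopy is that of Julg and Valette for groups acting on trees \cite{JV84}, and of Pimsner for Toeplitz algebras \cite{Pi97}. Our path of bimodules is an analogue of the representations of Pytlik and Szwarc \cite{PS86}. For scalar $q$, the inner product in Step 2 of the proof is that of the type B Fock space of Bo\.zejko, Ejsmont and Hasebe \cite{BEH15}, with their parameter $\alpha$ equal to $-t^2$. In one variable this amounts to the known description of conditional $q$-Gaussian laws by Al-Salam--Chihara polynomials \cite{BMS05}. Identity \eqref{zagier} is a form of Zagier's factorization \cite{Za92}. Compactness of the commutators of left and right operators was exploited by Shlyakhtenko \cite{Sh04}.

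\section{Preliminaries}

Inner products are linear in the second variable, and tensor products of C$^*$-algebras are minimal. We write $\BB$ and $\KK$ for bounded and compact operators. Let $\H$ be a separable complex Hilbert space. The ordinary inner product and operator norm on $\H^{\otimes n}$ carry a subscript $0$, and the ordinary adjoint is denoted by $\dagger$.

A \emph{twist} is a self-adjoint operator $T$ on $\H\otimes\H$ such that
\[
\rho:=\|T\|_0<1,\qquad T_1T_2T_1=T_2T_1T_2,
\]
where $T_k$ denotes $T$ acting on the legs $k$ and $k+1$. Put $c_0=1$ and $c_k=T_k\cdots T_1$. On $\H^{\otimes n}$ let
\begin{align*}
R_n&=1+T_1+T_1T_2+\dots+T_1\cdots T_{n-1},\\
R_n'&=1+T_{n-1}+T_{n-1}T_{n-2}+\dots+T_{n-1}\cdots T_1 .
\end{align*}
For $n\geq2$ these satisfy
\begin{align}
R_n&=1+T_1(1\otimes R_{n-1})=R_{n-1}\otimes1+c_{n-1}^\dagger,\label{recL}\\
R_n'&=1+T_{n-1}(R_{n-1}'\otimes1)=1\otimes R_{n-1}'+c_{n-1}.\label{recR}
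\end{align}
By \cite{BS94}, the operators given by $P_0=1$ and
\[
P_n=(1\otimes P_{n-1})R_n=(P_{n-1}\otimes1)R_n'
\]
are positive and invertible. Let $\F_n$ be $\H^{\otimes n}$ with the inner product $\langle\,\cdot\,,P_n\,\cdot\,\rangle_0$. The \emph{Fock space} is $\F=\bigoplus_{n\geq0}\F_n$, with $\F_0=\C\Omega$. Norms and adjoints without further marks refer to this inner product.

The concatenation maps $\ell:\H\otimes\F\to\F$ and $r:\F\otimes\H\to\F$ are bounded \cite{BS94}. On the underlying tensor powers they are the identity, and their adjoints are given on $\F_n$ by $\ell^*=R_n$ and $r^*=R_n'$. We shall often describe operators in this way. For a Hilbert space $\G$ and an operator $L:\H\otimes\G\to\G$ we write $L(\xi)=L(\xi\otimes\,\cdot\,)$. By \eqref{recL}, $L=\ell$ satisfies the \emph{Wick relation}
\begin{equation}\label{wick}
L^*L=1+(1\otimes L)T_1(1\otimes L^*)\qquad\text{on }\H\otimes\G,
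\end{equation}
where $T_1=T\otimes1$ acts on $\H\otimes\H\otimes\G$.

Put $s(\xi)=\ell(\xi)+\ell(\xi)^*$. For a real linear subspace $E\subset\H$ define
\[
\A_T(E)=C^*(1,\,s(\xi):\xi\in E)\subset\BB(\F).
\]
For $v\in\H$ let $T[v]\in\BB(\H)$ be given by $\langle\eta,T[v]\xi\rangle=\langle v\otimes\eta,T(\xi\otimes v)\rangle_0$. We call $E$ \emph{$T$-invariant} if $T[v]E\subset E$ for all $v\in\H$. This is a version of the crossing symmetry of \cite{CL23}. There are three main examples.
\begin{enumerate}
\item[(a)] Let $T(\xi\otimes\eta)=q\,\eta\otimes\xi$. Then $T[v]=q\|v\|^2\,1$, so every $E$ is $T$-invariant. If $\H$ is the complexification of $E=\H_\R$ we get $\A_q(\H_\R)$. If $E$ is a standard subspace we get the $q$-Araki--Woods C$^*$-algebra \cite{Hi03}.
\item[(b)] Let $(e_i)$ be an orthonormal basis and $T(e_i\otimes e_j)=q_{ij}\,e_j\otimes e_i$, with $q_{ij}=q_{ji}$ real and $\sup|q_{ij}|<1$. Each $T[v]$ is real and diagonal, so the real span $E$ of the $e_i$ is $T$-invariant. We get the mixed $q$-Gaussian C$^*$-algebra. Relation \eqref{wick} reads
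\begin{equation}\label{qij}
\ell(e_i)^*\ell(e_j)=\delta_{ij}1+q_{ij}\,\ell(e_j)\ell(e_i)^*.
\end{equation}
\item[(c)] More generally, let $E$ be the real span of an orthonormal basis for which
\[
\langle e_i\otimes e_j,T(e_k\otimes e_l)\rangle_0=\langle e_j\otimes e_l,T(e_i\otimes e_k)\rangle_0\qquad\text{for all }i,j,k,l.
\]
Then each $T[v]$ has a real matrix, so $E$ is $T$-invariant. By \cite[Section 4]{BS94}, the vacuum state $\tau=\langle\Omega,\,\cdot\,\Omega\rangle$ is a faithful trace on $\A_T(E)''$.
\end{enumerate}

Three elementary facts will be needed.
\begin{itemize}
\item (\textbf{Moving a letter}) Let $\B_k$ be the algebra generated by $1,T_1,\dots,T_{k-1}$ on $\H^{\otimes k}$. The braid relation gives $c_kT_{j+1}=T_jc_k$ for $1\leq j<k$. Hence
\begin{equation}\label{slide}
c_k(1\otimes Y)=(Y\otimes1)c_k,\qquad Y\in\B_k.
\end{equation}
It also gives
\begin{equation}\label{transp}
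T_1\cdots T_kT_{k+1}T_k\cdots T_1=T_{k+1}\cdots T_2T_1T_2\cdots T_{k+1},
\end{equation}
since both sides correspond to reduced words for the transposition of $1$ and $k+2$.

\item (\textbf{Comparison of norms}) Suppose that $\dim\H<\infty$ and that $Y$ is an operator on $\H^{\otimes n}$ which is self-adjoint for some inner product. Its norm for that inner product is its spectral radius, so
\begin{equation}\label{compare}
\|Y\|\leq\|Y\|_0 .
\end{equation}

\item (\textbf{Wold decomposition}) Let $\G=\bigoplus_{n\geq0}\G_n$ be a non-zero graded Hilbert space. Let $L:\H\otimes\G\to\G$ be bounded, raise the degree by one, and satisfy \eqref{wick}. Then $(L(\xi))_{\xi\in\H}$ is unitarily equivalent to a multiple of $(\ell(\xi))_{\xi\in\H}$.

To see this, let $U_0$ be the inclusion of $\mathcal N=\ker L^*$ in $\G$, and put $U_n=L(1\otimes U_{n-1}):\H^{\otimes n}\otimes\mathcal N\to\G$. By induction, \eqref{wick} and \eqref{recL} give $L^*U_n=(1\otimes U_{n-1})(R_n\otimes1)$. Therefore
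\[
\langle U_kx,U_ny\rangle=\delta_{kn}\langle x,(P_n\otimes1)y\rangle_0 .
\]
So the $U_n$ define an isometry $\F\otimes\mathcal N\to\G$ which intertwines $\ell(\xi)\otimes1$ and $L(\xi)$. It is onto by induction on the degree, because $\G_n$ is the sum of $\mathcal N\cap\G_n$ and the closure of $L(\H\otimes\G_{n-1})$.
\end{itemize}

\section{$K$-theory of the algebra $\A_T(E)$}

Recall that a $*$-homomorphism between separable C$^*$-algebras is a \emph{$KK$-equivalence} if its class is invertible for the Kasparov product. It then induces isomorphisms on $K_0$ and $K_1$. We refer to \cite{Bl98} for Kasparov theory. We shall verify the following criterion, which is the argument of Julg and Valette \cite{JV84} with bimodules in place of group representations.

\begin{prop}\label{criterion}
Let $A$ be a separable unital C$^*$-algebra and let $\G^0,\G^1$ be separable Hilbert spaces. Let $V:\G^1\to\G^0$ be an isometry such that $p=1-VV^*$ has rank one. Suppose that for $m\in\{0,1\}$ and $t\in[0,1]$ there are unital $*$-homomorphisms $\pi^m_t:A\to\BB(\G^m)\otimes A$ such that, for all $x\in A$,
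\begin{enumerate}
\item[\rm(i)] $t\mapsto\pi_t^m(x)$ is norm continuous and $\pi_t^m(x)-\pi_0^m(x)\in\KK(\G^m)\otimes A$;
\item[\rm(ii)] $\pi_0^m(x)=\sigma^m(x)\otimes1$, where $\sigma^m$ is a representation of $A$ on $\G^m$;
\item[\rm(iii)] $\pi_1^0(x)=p\otimes x+(V\otimes1)\pi_1^1(x)(V^*\otimes1)$.
\end{enumerate}
Then the unital inclusion $\iota:\C\to A$ is a $KK$-equivalence.
\end{prop}

\begin{proof}
Consider the graded Hilbert $A$-module $(\G^0\oplus\G^1)\otimes A$, with even part $\G^0\otimes A$. Equip it with the left actions $\pi_t^0\oplus\pi_t^1$ and the odd self-adjoint operator
\[
F=\begin{pmatrix}0&V\\V^*&0\end{pmatrix}\otimes1 .
\]
Then $1-F^2=p\otimes1$ is compact. By (iii), $F$ commutes with the left action at $t=1$. By (i), the commutators of $F$ with the left action are therefore compact for every $t$, and they are norm continuous in $t$. So we have a homotopy of Kasparov $(A,A)$-modules.

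At $t=1$ the module is the direct sum of $(A,\mathrm{id},0)$ and a degenerate module, by (iii). Its class is $1_A$. At $t=0$, by (ii), it is obtained by tensoring with $A$ from the triple
\[
\Bigl(\G^0\oplus\G^1,\ \sigma^0\oplus\sigma^1,\ \begin{pmatrix}0&V\\V^*&0\end{pmatrix}\Bigr).
\]
Slicing by a state of $A$ shows that this triple has compact commutators, so it defines a class $\gamma\in KK(A,\C)$. Hence $\gamma\otimes_\C[\iota]=1_A$. In the other order, $[\iota]\otimes_A\gamma\in KK(\C,\C)=\Z$ is the Fredholm index of $V^*$, which is $1$.
\end{proof}

We can now prove the general form of our result.

\begin{thm}\label{main}
Let $T$ be a twist on a finite dimensional Hilbert space $\H$, and let $E\subset\H$ be a $T$-invariant real subspace. Then the unital inclusion $\C\subset\A_T(E)$ is a $KK$-equivalence.
\end{thm}

\begin{proof}
Write $\A=\A_T(E)$. We apply Proposition \ref{criterion} with
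\[
\G^0=\F,\qquad\G^1=\F\otimes\H .
\]
In Steps 1--4 we fix $m\in\{0,1\}$ and drop it from the notation. Thus $\G=\bigoplus_n\G_n$, where $\G_n$ is $\H^{\otimes(n+m)}$ with the inner product defined by $P_n\otimes1^{\otimes m}\in\B_{n+m}$. We keep the letter $\ell$ for the concatenation $\H\otimes\G\to\G$. Its adjoint is $R_n$ on $\G_n$, acting on the first $n$ legs, and it is $0$ on $\G_0$.

\medskip\noindent\emph{Step 1: crossing a long word.}
Define $\beta:\H\otimes\G\to\G\otimes\H$ by $\beta=c_{n+m}$ on $\H\otimes\G_n$. By \eqref{slide}, $c_{n+m}$ intertwines the operators which define the two inner products. So $\beta^*=c_{n+m}^\dagger$, and \eqref{compare} applied to $\beta^*\beta$ gives
\begin{equation}\label{decay}
\bigl\|\beta|_{\H\otimes\G_n}\bigr\|\leq\rho^{\,n+m}.
\end{equation}
In particular $\beta$ is compact.

For $n\geq1$ put $C_n=c_{n-1}$ if $m=0$, and $C_n=T_n^2c_{n-1}$ if $m=1$. Then $C_n\in\B_{n+m}$. Regard it as a map $\H\otimes\G_{n-1}\to\G_n$, and let $C=\bigoplus_nC_n$. We have $C=r\beta$ if $m=0$, and $C=(r\otimes1)(1_\F\otimes T)\beta$ if $m=1$. So $C$ is compact. For $t\in[0,1]$ let
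\[
b_t=\ell-t^2C:\H\otimes\G\to\G .
\]
We claim that
\begin{equation}\label{mixed}
\ell^*b_t=1-t^2\beta^*\beta+(1\otimes b_t)T_1(1\otimes\ell^*).
\end{equation}
On $\H\otimes\G_{n-1}$ we have $\beta^*\beta=c_{n-1}^\dagger C_n$. This proves the claim for $n=1$, where the last term vanishes. Let $n\geq2$. Then $C_n=(1\otimes C_{n-1})T_1$, and $R_{n-1}$ commutes with $T_n$ when $m=1$. So \eqref{recL} and \eqref{slide} give
\[
R_nC_n=c_{n-1}^\dagger C_n+R_{n-1}C_n=\beta^*\beta+(1\otimes C_{n-1})T_1(1\otimes R_{n-1}).
\]
Subtracting $t^2$ times this from $R_n=1+T_1(1\otimes R_{n-1})$ proves \eqref{mixed}. Taking adjoints, we also get
\begin{equation}\label{mixedadj}
b_t^*\ell=1-t^2\beta^*\beta+(1\otimes\ell)T_1(1\otimes b_t^*).
\end{equation}

\medskip\noindent\emph{Step 2: a path of inner products.}
Define a degree-preserving map $G_t$ on the algebraic direct sum of the $\G_n$ by
\begin{equation}\label{defG}
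G_t=1\text{ on }\G_0,\qquad G_t\ell=b_t(1\otimes G_t).
\end{equation}
Explicitly, on $\G_n$,
\begin{equation}\label{product}
G_t=(1-t^2C_n)(1-t^2\,1\otimes C_{n-1})\cdots(1-t^2\,1^{\otimes(n-1)}\otimes C_1)\in\B_{n+m}.
\end{equation}
By \eqref{slide} and its adjoint, $1\otimes G_t$ commutes with $\beta^*\beta$. We show by induction on the degree that
\begin{equation}\label{adjG}
\ell^*G_t=(1\otimes G_t)b_t^* .
\end{equation}
Both sides vanish on $\G_0$. Suppose that \eqref{adjG} holds on $\G_{n-1}$. Then on $\H\otimes\G_{n-1}$ we have
\begin{align*}
\ell^*G_t\ell&=\ell^*b_t(1\otimes G_t)\\
&=(1\otimes G_t)(1-t^2\beta^*\beta)+(1\otimes b_t)T_1(1\otimes1\otimes G_t)(1\otimes b_t^*)\\
&=(1\otimes G_t)\bigl(1-t^2\beta^*\beta+(1\otimes\ell)T_1(1\otimes b_t^*)\bigr)\\
&=(1\otimes G_t)b_t^*\ell,
\end{align*}
by \eqref{defG}, \eqref{mixed} and \eqref{mixedadj}. Since $\ell(\H\otimes\G_{n-1})=\G_n$, this proves \eqref{adjG}. Taking adjoints in \eqref{adjG} shows that $G_t^*$ satisfies the recursion \eqref{defG}. Hence $G_t$ is self-adjoint on each $\G_n$.

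If $m=0$, the last factor in \eqref{product} is the scalar $1-t^2$, which vanishes at $t=1$. In that case let $\widehat G_t$ be $1$ on $\G_0$ and, on $\G_n$ with $n\geq1$, the product \eqref{product} with its last factor omitted. If $m=1$, put $\widehat G_t=G_t$. In both cases $\widehat G_t$ is self-adjoint on each $\G_n$ for $t<1$, and by continuity also for $t=1$.

Since $\|C_k\|_0\leq\rho^{\,k-1+2m}$, the restriction of $\widehat G_t$ to $\G_n$ is a product of factors $1-t^2Y_k$ with $\|Y_k\|_0\leq\rho^k$, for distinct integers $k\geq1$. Put $\kappa=\prod_{k\geq1}(1-\rho^k)^{-1}<\infty$. Applying \eqref{compare} on each $\G_n$, we obtain
\[
\|\widehat G_t\|\leq\kappa,\qquad\|\widehat G_t^{-1}\|\leq\kappa,\qquad\|\widehat G_t-\widehat G_u\|\leq\frac{\kappa}{1-\rho}\,|t^2-u^2|
\]
for all $t,u\in[0,1]$. Thus $\widehat G_t$ is a norm continuous path of invertible self-adjoint operators on $\G$. It starts at $1$, so it consists of positive operators. It follows that $G_t$ is bounded, positive and invertible for $t<1$.

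\medskip\noindent\emph{Step 3: a path of creation operators.}
For $t<1$ put
\[
a_t=G_t^{1/2}\,\ell\,(1\otimes G_t^{-1/2}):\H\otimes\G\to\G .
\]
This coincides with $\widehat G_t^{1/2}\ell(1\otimes\widehat G_t^{-1/2})$, except that for $m=0$ there is an additional factor $\sqrt{1-t^2}$ on $\H\otimes\G_0$. So $a_t$ extends to a norm continuous path on $[0,1]$, with $a_0=\ell$. We claim that for all $t\in[0,1]$,
\begin{gather}
a_t-\ell\ \text{ is compact},\label{a1}\\
a_t^*a_t=1-t^2\beta^*\beta+(1\otimes a_t)T_1(1\otimes a_t^*),\label{a2}\\
(a_t^*\otimes1)\beta=(1\otimes\beta)T_1(1\otimes a_t^*).\label{a3}
\end{gather}
By continuity we may assume that $t<1$.

By \eqref{defG}, the operator $G_t\ell-\ell(1\otimes G_t)=-t^2C(1\otimes G_t)$ is compact. Hence $f(G_t)\ell-\ell(1\otimes f(G_t))$ is compact for polynomials $f$, and then for continuous $f$. Taking the square root for $f$ gives \eqref{a1}.

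By \eqref{adjG} we have $a_t^*=(1\otimes G_t^{1/2})b_t^*G_t^{-1/2}$. So \eqref{a2} is \eqref{mixedadj} conjugated by $1\otimes G_t^{1/2}$.

Finally, the restrictions of $G_t^{\pm1/2}$ to $\G_n$ are polynomials in the restriction of $G_t$, so they lie in $\B_{n+m}$. Therefore, on $\G_n$ with $n\geq1$, the operator $a_t^*=(1\otimes G_t^{-1/2})R_nG_t^{1/2}$ is given by an element of $\B_{n+m}$. Now \eqref{a3} on $\H\otimes\G_n$ follows from \eqref{slide} and $c_{n+m}=(1\otimes c_{n+m-1})T_1$. On $\H\otimes\G_0$ both of its sides vanish.

\medskip\noindent\emph{Step 4: the homomorphisms.}
Define operators from $\H\otimes\G\otimes\F$ to $\G\otimes\F$ by
\[
D=(1_\G\otimes\ell)(\beta\otimes1_\F),\qquad L_t=a_t\otimes1_\F+tD .
\]
So $D$ moves a letter across the word in $\G$ and then creates it in $\F$. We check that $L_t$ satisfies the Wick relation, writing $a$ for $a_t\otimes1_\F$. From \eqref{a3} and its adjoint,
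\[
a^*D=(1\otimes D)T_1(1\otimes a^*),\qquad D^*a=(1\otimes a)T_1(1\otimes D^*).
\]
Identity \eqref{transp} says that, on $\H\otimes\G\otimes\H$,
\[
(\beta^*\otimes1)(1_\G\otimes T)(\beta\otimes1)=(1\otimes\beta)(T\otimes1_\G)(1\otimes\beta^*).
\]
Together with the Wick relation for $\ell$ on $\F$, this gives
\[
D^*D=\beta^*\beta\otimes1_\F+(1\otimes D)T_1(1\otimes D^*).
\]
When we expand $L_t^*L_t$ using these formulas and \eqref{a2}, the two terms $t^2\beta^*\beta$ cancel. What remains is \eqref{wick} for $L_t$.

The operator $L_t$ raises the total degree of $\G\otimes\F$ by one. By the Wold decomposition there is a unital $*$-homomorphism
\[
\pi_t:C^*(1,\,\ell(\xi):\xi\in\H)\to\BB(\G\otimes\F),\qquad\pi_t(\ell(\xi))=L_t(\xi).
\]
It satisfies
\begin{equation}\label{pis}
\pi_t(s(\xi))=\bigl(a_t(\xi)+a_t(\xi)^*\bigr)\otimes1+t\bigl(D(\xi)+D(\xi)^*\bigr).
\end{equation}

We claim that $D(\xi)+D(\xi)^*\in\KK(\G)\otimes\A$ for $\xi\in E$. This is the only place where the invariance of $E$ is used. The operator $D(\xi)$ preserves each $\G_n\otimes\F$, and by \eqref{decay} the norms of these blocks tend to $0$. So it is enough to treat one block.

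Put $k=n+m$. By \eqref{slide}, the block of $D(\xi)$ commutes with $\B_k\otimes1$, and in particular with the operator defining the inner product of $\G_n$. Its adjoint is therefore unchanged if we give $\G_n=\H^{\otimes k}$ the ordinary inner product. Do so, and let $\omega_v$ be the vector functional of a simple tensor $v=v_1\otimes\dots\otimes v_k$. The definition of $c_k$ gives $(\omega_v\otimes\mathrm{id})(D(\xi))=\ell(T[v_k]\cdots T[v_1]\xi)$. Hence
\[
(\omega_v\otimes\mathrm{id})\bigl(D(\xi)+D(\xi)^*\bigr)=s\bigl(T[v_k]\cdots T[v_1]\xi\bigr)\in\A .
\]
By polarization in each leg, the functionals $\omega_v$ span the dual of $\BB(\H^{\otimes k})$. This proves the claim.

By \eqref{pis}, $\pi_t$ therefore maps $\A$ into $\BB(\G)\otimes\A$. By \eqref{a1} and the claim, $\pi_t$ and $\pi_0$ agree modulo the ideal $\KK(\G)\otimes\A$ on the generators of $\A$, and so they agree modulo this ideal on all of $\A$. Norm continuity in $t$ also passes from the generators to $\A$. Lastly, $L_0=\ell\otimes1_\F$. Conditions (i) and (ii) of Proposition \ref{criterion} are thus verified.

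\medskip\noindent\emph{Step 5: the endpoint.}
Set $t=1$, drop this subscript, and restore the superscript $m$. The right concatenation $r:\G^1\to\G^0$ maps $\G_n^1$ bijectively onto $\G^0_{n+1}$, and $r\ell=\ell(1\otimes r)$. For $n\geq1$, \eqref{recR} and \eqref{slide} give
\begin{equation}\label{zagier}
\begin{split}
R_{n+1}'(1-c_n)&=(1\otimes R_n'+c_n)-\bigl(c_n+T_n(R_n'\otimes1)c_n\bigr)\\
&=(1-T_nc_n)(1\otimes R_n').
\end{split}
\end{equation}
Since $T_nc_n=T_n^2c_{n-1}$, this says that $r^*b^0=b^1(1\otimes r^*)$ on $\H\otimes\Omega^\perp$. On the same subspace we have $\widehat G^0\ell=b^0(1\otimes\widehat G^0)$, by the definition of $\widehat G^0$. So the operator $Y=r^*\widehat G^0r$ on $\G^1$ satisfies
\[
Y\ell=r^*\widehat G^0\ell(1\otimes r)=r^*b^0(1\otimes\widehat G^0r)=b^1(1\otimes Y).
\]
Moreover $Y=1$ on $\G^1_0$. Comparing with \eqref{defG}, we find that $Y=G^1$. Hence
\[
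V=(\widehat G^0)^{1/2}\,r\,(G^1)^{-1/2}
\]
is an isometry from $\G^1$ onto $\Omega^\perp\subset\G^0$.

The formulas for $a^m$ in Step 3 give $a^0(1\otimes V)=Va^1$. On $\G_n^1$ the map $V$ is given by an element of $\B_{n+1}$. Both $\beta^1$ on $\H\otimes\G^1_n$ and $\beta^0$ on $\H\otimes\G^0_{n+1}$ are given by $c_{n+1}$. So \eqref{slide} yields $\beta^0(1\otimes V)=(V\otimes1)\beta^1$. It follows that
\[
L^0(\xi)(V\otimes1)=(V\otimes1)L^1(\xi),\qquad\xi\in\H .
\]
On the other hand, $a^0$ vanishes on $\H\otimes\Omega$, and $\beta^0(\xi\otimes\Omega)=\Omega\otimes\xi$. Therefore
\[
L^0(\xi)(\Omega\otimes\zeta)=\Omega\otimes\ell(\xi)\zeta,\qquad\zeta\in\F .
\]
With $p$ the projection onto $\C\Omega$, the last two identities say that
\[
L^0(\xi)=p\otimes\ell(\xi)+(V\otimes1)L^1(\xi)(V^*\otimes1).
\]
Both sides of condition (iii) are $*$-homomorphisms in $x$, so (iii) follows. Proposition \ref{criterion} now completes the proof.
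\end{proof}

\begin{rem}
In the $q$-Gaussian case, with $N$ the number operator, formula \eqref{pis} becomes
\[
\pi^m_t(s(\xi))=\bigl(a_t(\xi)+a_t(\xi)^*\bigr)\otimes1+t\,q^{N+m}\otimes s(\xi).
\]
The operator $q^N$ is the one that appears in \cite{Wen16}: for a unit vector $f$ orthogonal to the generator, the conditional expectation of $s(f)xs(f)$ onto the generator subalgebra is obtained by applying $q^N$ to $x$. For one generator $q^N$ is Hilbert--Schmidt. For $d$ generators the square of its Hilbert--Schmidt norm is $\sum_n(dq^2)^n$. Our argument needs only its compactness, which explains why no relation between $q$ and $d$ appears.
\end{rem}

Infinitely many generators are handled by an inductive limit. The first corollary and the second together give the theorem stated in the Introduction.

\begin{cor}\label{infinite}
In examples {\rm(a)} and {\rm(b)}, with $\H$ of finite or infinite dimension,
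\[
K_0(\A_T(E))=\Z[1]\cong\Z,\qquad K_1(\A_T(E))=0 .
\]
In example {\rm(b)}, and in particular for $\A_q(\H_\R)$, the inclusion $\C\subset\A_T(E)$ is a $KK$-equivalence.
\end{cor}

\begin{proof}
Choose increasing finite dimensional real subspaces $E_n\subset E$ with dense union. In case (b), take $E_n$ to be the span of the first $n$ basis vectors. Then $T$ restricts to a twist on $\H_n=E_n+iE_n$, and $E_n$ is invariant for it. By \eqref{qij}, applied in case (a) to a basis extending one of $\H_n$, the restriction of $\ell$ to $\H_n\otimes\F$ satisfies the Wick relation of the restricted twist. By the Wold decomposition, $A_n=C^*(1,s(E_n))\subset\BB(\F)$ is isomorphic to the algebra built on the Fock space of $\H_n$. So $\C\subset A_n$ is a $KK$-equivalence by Theorem \ref{main}. The union of the $A_n$ is dense in $A=\A_T(E)$, and the first assertion follows from the continuity of $K$-theory.

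In case (b), let $\phi_n$ be the trace-preserving conditional expectation of $A''$ onto $A_n''$. On $\F$ it fixes the words in the first $n$ letters and kills all other words. Under $x\mapsto x\Omega$, polynomials in the generators correspond exactly to finite linear combinations of words, so $\phi_n(A)\subset A_n$. Thus the $\phi_n:A\to A_n$ are completely positive contractions converging to the identity in the point-norm topology. By \cite[Section 2.4]{MN06}, an inductive system with such maps has a Milnor exact sequence
\[
0\to{\varprojlim}^1KK_1(A_n,B)\to KK(A,B)\to\varprojlim KK(A_n,B)\to0
\]
for every separable C$^*$-algebra $B$. Here all the connecting maps are isomorphisms. So restriction $KK(A,B)\to KK(\C,B)$ is bijective for every such $B$, which means that $\C\subset A$ is a $KK$-equivalence.
\end{proof}

In the presence of a faithful trace, the computation of $K_0$ rules out projections and spectral gaps.

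\begin{cor}\label{gaps}
Let $A$ be a $q$-Gaussian or mixed $q$-Gaussian C$^*$-algebra as in {\rm(b)}, or an algebra as in {\rm(c)} with $\dim\H<\infty$. Then $(\mathrm{Tr}\otimes\tau)(e)$ is an integer for every projection $e\in M_n(A)$. The spectrum of a self-adjoint element of $M_n(A)$ has at most $n$ connected components, and the normalized spectral measure of each is a multiple of $1/n$. In particular $A$ has no projections other than $0$ and $1$, and every self-adjoint polynomial in the generators has connected spectrum.
\end{cor}

\begin{proof}
By Theorem \ref{main} or Corollary \ref{infinite}, $[e]=k[1]$ in $K_0(A)$ for some $k\in\Z$. So $(\mathrm{Tr}\otimes\tau)(e)=k$. As $\tau$ is faithful, $k\geq1$ unless $e=0$. Thus $M_n(A)$ cannot contain $n+1$ pairwise orthogonal non-zero projections, and a spectrum cannot be split into $n+1$ non-empty clopen sets. It therefore has at most $n$ components. Each of them is clopen, so its spectral projection belongs to $M_n(A)$.
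\end{proof}

Finally we combine our result with the structure theorems quoted in the Introduction.

\begin{cor}
Let $-1<q<1$ and $\dim\H_\R\geq2$. Then $\A_q(\H_\R)$ has the same Elliott invariant as the Jiang--Su algebra. Its unitary group is connected, and every projection in $M_n(\A_q(\H_\R))$ is unitarily equivalent to a projection in $M_n(\C)$. The algebras $\A_q(\ell^2)$, $-1<q<1$, are pairwise non-isomorphic, although all of them are $KK$-equivalent to $\C$.
\end{cor}

\begin{proof}
By Corollaries \ref{infinite} and \ref{gaps}, the ordered $K_0$-group with its unit is $(\Z,\Z_{\geq0},1)$, and $K_1=0$. The trace is unique by \cite{AJW26}. This is the invariant of the Jiang--Su algebra.

The algebra has stable rank one by \cite{KP26}. For a unital C$^*$-algebra of stable rank one, the group of components of the unitary group is $K_1$ \cite{Rie87}, and projections in its matrix algebras satisfy cancellation \cite[Section 6.5]{Bl98}. This gives the next two assertions.

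By uniqueness of the trace, an isomorphism $\A_q(\ell^2)\cong\A_{q'}(\ell^2)$ extends to the weak closures. Ding and Yang \cite{DY26} proved that these von Neumann algebras are isomorphic only if $q=q'$.
\end{proof}

\end{document}
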